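\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{conjecture}{Conjecture}
\numberwithin{equation}{section}

\newcommand\R{\mathbf{R}}
\newcommand\Z{\mathbf{Z}}
\newcommand\T{\mathbf{T}}
\newcommand\eps{\varepsilon}
\newcommand\D{\mathcal{D}}
\newcommand\E{\mathcal{E}}
\newcommand\I{\mathcal{I}}
\newcommand\Q{\mathcal{Q}}

\begin{document}

\title[Erd\H{o}s--Szekeres products]{The Littlewood problem for Erd\H{o}s--Szekeres products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The \emph{product problem} of Erd\H{o}s and Szekeres asks how small the maximum of $|(1-z^{a_1})\cdots(1-z^{a_n})|$ on the unit circle can be, for positive integers $a_1,\dots,a_n$. We show that this maximum is always at least $\exp((\log n)^{2-o(1)})$. It had been conjectured to outgrow every power of $n$, and the best published bound was $2\sqrt n$. Our bound comes from an analogue of Littlewood's conjecture, in which we determine the exponent: the least possible $L^1$ norm of the logarithm of the modulus of such a product is $(\log n)^{2+o(1)}$. This remains true if binomials are also allowed in the denominator, so the bound on the maximum extends to every product of cyclotomic polynomials with a zero of order $n$.
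\end{abstract}

\maketitle

\section{Introduction}

The \emph{product problem} of Erd\H{o}s and Szekeres \cite{es} asks for the rate of growth of
$$ f(n) \coloneqq \inf_{a_1,\dots,a_n}\ \max_{|z|=1} \prod_{i=1}^n |1-z^{a_i}|, $$
where $a_1,\dots,a_n$ range over positive integers, not necessarily distinct. The problem is related to the Prouhet--Tarry--Escott problem \cite{borwein} and to Chowla's problem on the minimum of a cosine sum \cite{atkinson}. The original upper bound was lowered by Atkinson \cite{atkinson}, Odlyzko \cite{odlyzko} and Kolountzakis \cite{kol}, and then by Belov and Konyagin \cite{bk}, who reached
\begin{equation}\label{bk-bound}
\log f(n) \ll \log^4 n.
\end{equation}
In the other direction there is the following conjecture, which goes back to Erd\H{o}s; see \cite{borwein} and \cite{tang} for its history and for further references.

\begin{conjecture}
For every $A>0$, one has $f(n) \geq n^A$ for all sufficiently large $n$.
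\end{conjecture}

The bound $f(n) \geq \sqrt{2n}$ from \cite{es} stood until Tang \cite{tang} recently raised it to $2\sqrt n$. Better bounds are available under hypotheses on the $a_i$, for instance if they grow slowly or rapidly \cite{bill}, or if they are dense or contain a large dissociated set \cite{bc}.

Like Bourgain and Chang \cite{bc}, we take logarithms and study an $L^1$ norm. It costs nothing to allow binomials in the denominator as well. Write $\T \coloneqq \R/\Z$ and $e(t) \coloneqq e^{2\pi i t}$. Let $m$ be a finitely supported \emph{integer-valued} function on the positive integers, put $n \coloneqq \sum_a |m(a)|$, and define
$$ G(t) \coloneqq -2\sum_a m(a) \log|1-e(at)|, \qquad g(t) \coloneqq \sum_a m(a) \big(e(at)+e(-at)\big). $$
The Fourier series of $\log|1-e(t)|$ gives the expansion
\begin{equation}\label{dilates}
G(t) = \sum_{j=1}^\infty \frac{g(jt)}{j}
\end{equation}
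in $L^2(\T)$. Applying Parseval's identity to each $a$ separately, we also have
\begin{equation}\label{tail}
\Big\| \sum_{j \in J} \frac{g(j\,\cdot)}{j} \Big\|_2 \leq \frac{2n}{\sqrt y}
\end{equation}
whenever $y$ is a positive integer and all elements of $J$ exceed $y$. Since $G$ has mean zero, any polynomial of the form $P(z) = \pm\prod_a (1-z^a)^{m(a)}$ obeys
\begin{equation}\label{sup-l1}
\log \max_{|z|=1} |P(z)| \geq \tfrac14 \|G\|_1 .
\end{equation}

Let $K_n$ be the infimum of $\|G\|_1$ over all $m$ with $\sum_a|m(a)|=n$. The corresponding question for $g$ is Littlewood's problem, solved by Konyagin \cite{kon} and by McGehee, Pigno and Smith \cite{mps}; the answer there is of order $\log n$. For $G$ there is an easy upper bound with one more logarithm.

\begin{proposition}\label{upper}
For $n \geq 2$ one has $K_n \ll \log^2 n$.
\end{proposition}

\begin{proof}
Take $m$ to be the indicator function of $\{1,\dots,n\}$. Then $g+1$ is a Dirichlet kernel, so $\|g\|_1 \ll \log n$. Use the triangle inequality on the terms $j \leq n^2$ of \eqref{dilates}, and \eqref{tail} on the others.
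\end{proof}

One might expect the dilates in \eqref{dilates} to cancel each other, but the following heuristic suggests that they do not. In the example just used, a fixed proportion of the $L^1$ norm of $g$ comes from the arc $|t| \leq n^{-1/2}$. Hence $g(qt)/q$ has mass of order $\frac1q \log n$ on short arcs around the fractions $b/q$. Discard the arcs for which $b/q$ is not in lowest terms. The remaining arcs are disjoint as $q$ ranges up to $n^{1/10}$, and summing over $q$ produces the second logarithm. Our main result is that, apart from lower order factors, no choice of $m$ does better than this example.

\begin{theorem}\label{main}
For every $\eps>0$, one has $K_n \geq (\log n)^{2-\eps}$ for all sufficiently large $n$. Consequently $K_n = (\log n)^{2+o(1)}$.
\end{theorem}

This proves the conjecture above in a stronger form, and for a larger class of polynomials.

\begin{corollary}\label{cor}
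One has
$$ f(n) \geq \exp\big( (\log n)^{2-o(1)} \big). $$
The same lower bound holds for $\max_{|z|=1}|P(z)|$ whenever $P$ is a monic integer polynomial whose zeros all lie on the unit circle, one of them having multiplicity at least $n$.
\end{corollary}

\begin{proof}
The first claim follows from \eqref{sup-l1} and Theorem \ref{main}. For the second, $P$ is a product of cyclotomic polynomials by Kronecker's theorem, so $P(z) = \pm\prod_a (1-z^a)^{m(a)}$ for some integers $m(a)$. A primitive $q$-th root of unity is a zero of order $\sum_{q | a} m(a)$. Thus $\sum_a |m(a)| \geq n$, and we conclude in the same way.
\end{proof}

Some hypothesis on the zeros is needed here, since there are non-zero integer polynomials divisible by $(1-z)^n$ whose maximum modulus is $O(n^2)$; see \cite{borwein}. We do not determine the order of $\log f(n)$. The gap between the exponent $2$ in Corollary \ref{cor} and the exponent $4$ in \eqref{bk-bound} remains, and Proposition \ref{upper} shows that it cannot be narrowed through \eqref{sup-l1}.

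Our strategy comes from Tao's work \cite{tao} on the lonely runner conjecture. There, a first moment that is too small forces a higher moment to be large, by H\"older's inequality. This places many of the speeds in a progression. Medium-sized primes then supply disjoint major arcs, the ``petals'' of a sunflower of Bohr sets, and their contributions add up to a logarithmic gain. We follow the same route. If $\|G\|_1$ is small, H\"older's inequality shows that the large values of a dyadic piece of $g$ are confined to a few rank one Bohr sets (Proposition \ref{cover}). On these sets we build a test function by the method of \cite{mps}, which gives one logarithm. We then place a copy of it on the petals of denominator $q$, for many $q$ at once, which gives the other. This is done in Section \ref{main-sec}. A preliminary reduction to exponents of moderate size, in Section \ref{reduce-sec}, is modelled on the finite checking theorem of \cite{tao}.

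The main difficulty is that $g$ itself might have mass on the petals, and so cancel its own dilates. For real coefficients this can happen, as one sees by applying M\"obius inversion to \eqref{dilates} with a prescribed $G$. Proposition \ref{farey} excludes it for integer coefficients, once we discard some primes. The loss from discarding them is governed by a certain partial $L^1$ norm of $g$, and our test function gains that same quantity back.

Several other ingredients are borrowed. Sieving a sum of dilates appears in \cite{bourgain} and \cite{bc}. Rudin's inequality is used to bound dissociated subsets in \cite{bc}, and Bedert \cite{bedert} combines such a bound with a passage to a smaller model. Additive structure in sets of small Fourier $L^1$ norm is studied in \cite{bedert} and \cite{bg}. The proof of Proposition \ref{farey} uses the principle that subsets of a large spectrum have many additive quadruples \cite{shkredov}, and almost integer-valued functions in the spirit of \cite{gs}.

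\section{Notation and preliminaries}

Throughout, $n$ is large, and we abbreviate
$$ \ell \coloneqq \log n, \qquad \lambda \coloneqq \log\log n. $$
The symbols $O(\cdot)$, $\ll$ and $o(1)$ have their usual meaning as $n \to \infty$, and are uniform in $m$. We write $\#S$ for the cardinality of a set, $|E|$ for Haar measure, and $\|t\|$ for the distance from $t$ to the nearest integer. The \emph{rank one Bohr sets} are
$$ B(d;\rho) \coloneqq \{ t \in \T : \|dt\| \leq \rho \}. $$
We set $\langle F,H\rangle \coloneqq \int F \overline H$ and $\hat F(k) \coloneqq \int_\T F(t) e(-kt)\,dt$. The \emph{frequencies} of $F$ are the $k$ with $\hat F(k) \neq 0$. For an interval $I$ of integers, possibly infinite, $\Delta_I$ is the projection onto the frequencies in $I$, and $g_I \coloneqq \Delta_I g$. For a positive integer $j$ we put
$$ R_j F(x) \coloneqq \frac1j \sum_{t \in \T:\ jt = x} F(t), $$
so that $\langle H(j\,\cdot), F \rangle = \langle H, R_j F\rangle$ and $\widehat{R_jF}(k) = \hat F(jk)$.

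We use the following classical facts; see \cite{zyg} for the first two, \cite{tv} for the third and \cite{ik} for the last two.
\begin{itemize}
\item[(i)] (Riesz) The norm of $\Delta_I$ on $L^p$ is $O(p)$ for $2 \leq p<\infty$, and $O(\frac1{p-1})$ for $1<p\leq 2$. On $L^1$ it is $O(\log(2+\#I))$.
\item[(ii)] (Jackson) Let $M \geq 1$. A function on $\T$ with Lipschitz constant $A$ is uniformly within $O(A/M)$ of a trigonometric polynomial of degree less than $M$. The same holds on $[-1,1]$ with algebraic polynomials.
\item[(iii)] (Rudin) If $b_1,\dots,b_D$ are \emph{dissociated}, meaning that they obey no non-trivial linear relation with coefficients in $\{-1,0,1\}$, then $\|\sum_s \pm e(b_s\,\cdot)\|_p \ll \sqrt{pD}$ for $p \geq 2$ and any signs.
\item[(iv)] (Large sieve) If $\Theta \subset \T$ is $\frac1L$-separated, then
$$ \sum_{\theta\in\Theta} \Big|\sum_{0 \leq l<L} c_l e(l\theta)\Big|^2 \leq 2L\sum_l |c_l|^2. $$
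\item[(v)] (Mertens) The product $\prod_{p \leq X}(1+\frac1p)$ is comparable to $\log X$ for $X \geq 2$. Hence the product of $1+\frac1p$ over any set of at most $X$ primes is $O(\log X)$.
\end{itemize}

The one deep input is Sanders' form of the Bogolyubov--Ruzsa lemma. The \emph{energy} of a finite set $S\subset\Z$ is the number of solutions to $s_1+s_2=s_3+s_4$ in $S$.

\begin{proposition}[Progressions from energy]\label{sanders}
Let $\Gamma \geq 3$, and let $S \subset \Z$ be a finite non-empty set of energy at least $(\#S)^3/\Gamma$. Then there is $S' \subset S$ with $\#S' \geq \Gamma^{-O(1)}\#S$ and $\#(3S'-2S') \leq \Gamma^{O(1)}\#S$, such that $2S'-2S'$ contains a proper symmetric generalised arithmetic progression of rank $O(\log^6\Gamma)$ and size at least $\exp(-O(\log^7\Gamma))\#S$.
\end{proposition}

\begin{proof}
The Balog--Szemer\'edi--Gowers theorem and the Pl\"unnecke--Ruzsa inequalities (see \cite{tv}) give a set $S'$ with the first two properties. Now apply \cite[Theorem 1.1]{sanders} with both sets equal to $S'$.
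\end{proof}

For a finite set $\Pi$ of primes, let $G_\Pi$ be the part of the sum \eqref{dilates} in which $j$ has no prime factor in $\Pi$. By inclusion-exclusion, $G_\Pi(t)$ is the sum of $\mu(d)G(dt)/d$ over the squarefree $d$ composed of primes in $\Pi$. Therefore
\begin{equation}\label{sieve}
\|G_\Pi\|_1 \leq \|G\|_1 \prod_{p\in\Pi}\Big(1+\frac1p\Big).
\end{equation}

We need two facts about Bohr sets. The first is a version of the sunflower phenomenon from \cite{tao}.

\begin{lemma}[The kernel is small]\label{kernel}
Let $d,j$ be coprime positive integers, and let $Y\geq1$ and $\rho>0$. Let $V$ be the union of the sets $B(rd;\rho)$ over all $1\leq r \leq Y$ coprime to $j$. Then $R_j 1_V \leq \max(1/j, 4Y^2\rho)$ everywhere.
\end{lemma}

\begin{proof}
Fix $t$. We count the residues $b$ modulo $j$ with $t+b/j \in V$. If $t+b/j \in B(rd;\rho)$ and $t+b'/j \in B(r'd;\rho)$, then $\|rr'd(b-b')/j\| \leq 2Y\rho$. When $2Y\rho j<1$ this forces $b=b'$. When $2Y\rho j \geq 1$, note that for each $r$ the $j$ points $rd(t+b/j)$ are equally spaced. So the count is at most $Y(1+2\rho j) \leq 4Y^2\rho j$.
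\end{proof}

\begin{lemma}[Projections nearly preserve Bohr sets]\label{commute}
If $H \in L^2$ is supported on $B(d;\rho)$ with $0<\rho<1/2$, and $I$ is a finite interval, then
$$ \|(1-e(d\,\cdot))\Delta_I H\|_2 \ll \rho^{1/2}\|H\|_2. $$
\end{lemma}

\begin{proof}
We have
$$ (1-e(d\,\cdot))\Delta_I H = \Delta_I\big((1-e(d\,\cdot))H\big) + (\Delta_I - \Delta_{I+d})\big(e(d\,\cdot)H\big). $$
The first term has norm $O(\rho\|H\|_2)$. The operator $\Delta_I-\Delta_{I+d}$ is the difference of two projections $\Delta_J$, each with $\#J=d$. If $F$ has frequencies in such a $J$, then $\frac1d\sum_{b=1}^d |F(t+b/d)|^2 = \|F\|_2^2$ for every $t$, and so $\int_{B(d;\rho)}|F|^2 = 2\rho\|F\|_2^2$. By duality, $\Delta_J$ has norm at most $(2\rho)^{1/2}$ on functions supported on $B(d;\rho)$. This bounds the second term.
\end{proof}

\section{Exponents of moderate size}\label{reduce-sec}

In proving Theorem \ref{main} we may assume that $\|G\|_1 \leq \ell^2$. This already gives some control on $g$.

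\begin{lemma}\label{crude}
If $\|G\|_1 \leq 2\ell^2$, then $\|g\|_{1+1/\ell} \ll \ell^3$. Moreover $|m(a)| \ll \ell^3$ for all $a$, and $\|g_I\|_1 \ll \ell^4$ for every interval $I$.
\end{lemma}

\begin{proof}
Let $\Pi$ consist of the primes up to $n^2$. Then $\|G_\Pi-g\|_2 \leq 2$ by \eqref{tail}, so $\|g\|_1 \ll \ell^3$ by \eqref{sieve}. This bounds $m$. As $\|g\|_\infty \leq 2n$, interpolation gives $\|g\|_{1+1/\ell} \ll \ell^3$. The last claim now follows from Riesz's theorem.
\end{proof}

We shall need to know that the exponents do not have too many prime factors. The next result arranges this.

\begin{proposition}\label{model}
Suppose that $\|G\|_1 \leq \ell^2$. Then there is an integer-valued $m'$ supported on $[1,\exp(\ell^9)]$, with $\sum_a|m'(a)|=n$, whose associated function $G'$ obeys $\|G'\|_1 \leq \|G\|_1+1$.
\end{proposition}

\begin{proof}
Let $b=(b_1,\dots,b_D)$ list a maximal dissociated subset of the support of $m$. By H\"older's inequality, Rudin's inequality with $p=\ell+1$, and Lemma \ref{crude},
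$$ D \leq \Big\langle g, \sum_{s} \operatorname{sgn}(m(b_s))\, e(b_s\,\cdot) \Big\rangle \ll \ell^3\sqrt{\ell D}, $$
so $D \ll \ell^7$. By maximality, each $a$ in the support of $m$ can be written as $\alpha_a\cdot b$ with $\alpha_a \in \{-1,0,1\}^D$.

Call $\xi\in\Z^D$ \emph{short} if its entries are at most $n^7$ in magnitude. We find a small $b' \in \Z^D$ that is orthogonal to exactly the same short vectors as $b$ (compare \cite{ft}). Let $U$ be the space of vectors orthogonal to all the short $\xi$ with $\xi\cdot b=0$. By Cramer's rule, $U$ has a basis of integer vectors with entries at most $D!\,n^{7D}$ in magnitude. Since $b \in U$, each remaining short $\xi$ defines a non-zero linear form on $U$, and there are at most $(3n^7)^D$ such forms. Their product is therefore non-zero at some combination $b'$ of the basis vectors with integer coefficients in $[0,(3n^7)^D]$. The entries of $b'$ have size $\exp(O(D\ell)) = \exp(O(\ell^8))$.

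The integers $|\alpha_a\cdot b'|$ are non-zero, distinct and at most $\exp(\ell^9)$. Set $m'(|\alpha_a\cdot b'|) \coloneqq m(a)$, and let $m'$ vanish elsewhere. Let $G_0$ and $G'_0$ be the truncations of \eqref{dilates} to $j \leq n^4$, for $m$ and $m'$ respectively. For $r \leq n^3$, the integral $\int G_0^r$ is a weighted count of the relations $\pm j_1a_1\pm\dots\pm j_ra_r=0$ with $j_1,\dots,j_r \leq n^4$. Each such relation has the form $\xi\cdot b=0$ with $\xi$ short. Hence $\int G_0^r = \int (G'_0)^r$.

Both truncations take values in $[-n^2,n^2]$. On this interval $|x|$ is within $O(1/n)$ of a polynomial of degree at most $n^3$, by Jackson's theorem. So $\|G_0\|_1$ and $\|G'_0\|_1$ differ by $O(1/n)$, and \eqref{tail} finishes the proof.
\end{proof}

\section{The large values of a block}\label{block-sec}

Fix $0<\eps<1$. From now on implied constants may depend on $\eps$. In view of Proposition \ref{model}, we assume for the rest of the paper that
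\begin{equation}\label{standing}
\|G\|_1 \leq 2\ell^2 \quad\text{and}\quad m \text{ is supported on } [1,\exp(\ell^9)].
\end{equation}
In particular Lemma \ref{crude} applies. Put $h_0 \coloneqq \lceil 5/\eps\rceil$ and
\begin{gather*}
\Gamma_h \coloneqq \exp(\lambda^{2h+2}) \quad (0\leq h\leq h_0), \qquad Z \coloneqq \exp(\lambda^{2h_0+3}),\\
\delta \coloneqq \exp(-\ell/\log^7 Z), \qquad Y \coloneqq \delta^{-1/10}.
\end{gather*}
These parameters are widely separated:
$$ \ell = \Gamma_0^{o(1)}, \qquad \Gamma_{h_0} = Z^{o(1)}, \qquad Z = Y^{o(1)}, \qquad Y = n^{o(1)}. $$
On the other hand $\log Z = \lambda^{O(1)}$ and $\log Y = \ell/\lambda^{O(1)}$.

The \emph{mass} of a set $S$ of positive integers is $\sum_{k\in S}|m(k)|$. For $N \geq n^{1/2}$, an \emph{$N$-block} is an interval $I=[y,2y)$ of positive integers with mass at most $2N$. For such a block and $0 \leq h \leq h_0$, we study the set
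\begin{equation}\label{E-def}
E \coloneqq \{ t \in \T: |g_I(t)| > \tau \}, \qquad \tau \coloneqq N/\Gamma_h.
\end{equation}
By Lemma \ref{crude},
\begin{equation}\label{E-size}
|E| \ll \ell^4\Gamma_h/N \quad\text{and}\quad \|g_I\|_2^2 \ll \ell^3 N.
\end{equation}

\begin{proposition}[Large values lie in few Bohr sets]\label{cover}
The set $E$ in \eqref{E-def} is covered by $\Gamma_h^{O(1)}$ Bohr sets $B(d;2\delta^4)$ with $1 \leq d \leq 2\delta^{12}y$.
\end{proposition}

\begin{proof}
Write $\Gamma \coloneqq \Gamma_h$ and $L \coloneqq \lceil \delta^{-16}\rceil$. Let $S$ be a subset of $I$, contained in the support of $m$, with mass greater than $\tau/2$. Put $H \coloneqq \sum_{k\in S}\operatorname{sgn}(m(k))e(k\,\cdot)$. By H\"older's inequality,
$$ \tau/2 < \langle g_I,H\rangle \leq \|g_I\|_1^{1/2}\|g_I\|_2^{1/2}\|H\|_4. $$
The energy of $S$ is at least $\|H\|_4^4$, and hence at least $\Gamma^{-O(1)}N^3$. It follows that $\Gamma^{-O(1)}N \leq \#S \leq 2N$, and Proposition \ref{sanders} provides a subset $S'$ of size at least $\Gamma^{-O(1)}N$.

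The progression in $2S'-2S'$ has at least $n^{1/3}$ elements and rank $o(\log^7 Z)$. Its longest side shows that $2S'-2S'$ contains $0,w,\dots,Lw$ for some positive integer $w$. Necessarily $Lw<2y$. Partition $\Z$ into \emph{tiles}, each a progression of length $L$ and difference $w$, and choose one point $k \in S'$ in each tile that meets $S'$. The sets $\{k,k+w,\dots,k+(L-1)w\}$ lie in $3S'-2S'$, and cover each integer at most twice. So $S'$ meets at most $\Gamma^{O(1)}N/L$ tiles.

Start with the whole support of $m$ in $I$, and keep removing such sets $S'$ until the remaining mass is at most $\tau/2$. This takes $\Gamma^{O(1)}$ steps. If $t \in E$, then one of the removed sets $S'$ obeys
$$ \Big|\sum_{k\in S'} m(k)e(kt)\Big| \geq \Gamma^{-O(1)}N. $$
For a tile $J$ with least element $k_J$, let
$$ p_J(\theta) \coloneqq \sum_{0\leq l<L} (m1_{S'})(k_J+lw)\,e(l\theta). $$
By the Cauchy--Schwarz inequality, the point $\theta=wt$ satisfies
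\begin{equation}\label{big-theta}
\sum_J |p_J(\theta)|^2 \geq \Gamma^{-O(1)}NL.
\end{equation}
By the large sieve and \eqref{E-size}, a maximal $\frac1L$-separated set $\Theta$ of solutions to \eqref{big-theta} has $\Gamma^{O(1)}$ elements. For each $\theta\in\Theta$, Dirichlet's theorem gives $1 \leq u\leq\delta^{-4}$ with $\|u\theta\| \leq \delta^4$. If $wt$ is within $1/L$ of $\theta$, then $t \in B(uw;2\delta^4)$, and $uw \leq 2\delta^{12}y$. Taking the union over $S'$ and $\theta$ gives the claim.
\end{proof}

For positive integers $d$ and $v\leq Y$, define the \emph{petal set} $M(d,v)$ to consist of those $t\in\T$ for which $dt$ is within $2\delta$ of a reduced fraction with denominator $v$. It has measure at most $4\delta v$. For fixed $d$ these sets are disjoint, because $4\delta<Y^{-2}$. We now show that $g_I$ is almost orthogonal to functions that live on petals and have small Fourier coefficients. This is where we make essential use of the integrality of $m$.

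\begin{proposition}[Blocks avoid the petals]\label{farey}
Let $I,\tau,E$ be as in \eqref{E-def}, and let $\Lambda \geq 1/2$ obey $\int_E|g_I| \leq \Lambda$. Let $\D$ be a set of at most $Z$ positive integers. Then there is a set $\E$ of at most $\exp(O(\Lambda\log^2 Z))$ primes with the following property. Suppose that $\Phi$ is measurable, $|\Phi|\leq1$, and
\begin{itemize}
\item[(a)] $\Phi$ vanishes outside the union of those $M(d,v)$ for which $d\in\D$, $1<v\leq Y$, and $v$ has no prime factor in $\E$;
\item[(b)] $|\hat\Phi(k)| \leq \beta$ whenever $0<|k|\leq\exp(\ell^{10})$.
\end{itemize}
Then $|\langle g_I,\Phi\rangle| \ll \ell^4\beta\tau+1/Z$.
\end{proposition}

\begin{proof}
We first choose $\E$. Put $r_0 \coloneqq \lceil 50\Lambda+\log Z\rceil$ and $\eta \coloneqq Z^{-8r_0}$. For $\mathbf t\in\T^r$, let $s(\mathbf t) \in \T$ be the sum of the coordinates. For a prime $p$, let $U(d,p)$ be the union of the $M(d,v)$ over multiples $v\leq Y$ of $p$. We place $p$ in $\E$ if
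$$ |\{\mathbf t\in E^r: s(\mathbf t)\in U(d,p)\}| > \eta|E|^r $$
for some $d\in\D$ and $1 \leq r\leq r_0$. For fixed $d$, each point lies in at most $\ell$ of the sets $U(d,p)$. Hence $\#\E \leq r_0Z\ell/\eta$, which is acceptable.

Next we replace $g_I$ by a function built from its large values. Let
$$ \varrho \coloneqq (1-\tau/|g_I|)_+, \qquad g^\sharp \coloneqq \varrho g_I, \qquad g^\flat \coloneqq g_I-g^\sharp, $$
where $\varrho$ is understood to vanish outside $E$. Then $\|g^\sharp\|_1\leq\Lambda$. Also $|g^\flat| = \min(|g_I|,\tau)$, so $\|g^\flat\|_2^2 \ll \ell^4\tau$. Both functions inherit the symmetry $g_I(-t)=\overline{g_I(t)}$, and so have real Fourier coefficients. Consider
$$ \Omega(x) \coloneqq x-\frac{\sin 2\pi x}{2\pi} = \sum_{r\geq3,\ r \text{ odd}} \pm\frac{(2\pi)^{r-1}}{r!}x^r. $$
We have $\Omega(a+x)=a+O(x^2)$ for all integers $a$ and real $x$. Since $\hat g_I(k)$ is an integer, Parseval's identity gives
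\begin{equation}\label{round}
\langle g_I,\Phi\rangle = \sum_k \Omega\big(\widehat{g^\sharp}(k)\big)\overline{\hat\Phi(k)} + O\Big(\sum_k |\widehat{g^\flat}(k)|^2|\hat\Phi(k)|\Big).
\end{equation}

In the error term, the range $0<|k|\leq\exp(\ell^{10})$ contributes $O(\ell^4\beta\tau)$ by (b). The term $k=0$ is $O(\ell^8 Z Y^2\delta) = O(1/Z)$ by (a). For the remaining $k$, observe that $g^\flat$ is $g_I$ followed by the nearest point projection onto a disc. By \eqref{standing} its Lipschitz constant is at most $\exp(2\ell^9)$. Thus $|\widehat{g^\flat}(k)| \ll \exp(2\ell^9)/|k|$, and these $k$ also contribute $O(1/Z)$.

The main term in \eqref{round} equals
\begin{equation}\label{series}
\sum_{r\geq3,\ r \text{ odd}} \pm\frac{(2\pi)^{r-1}}{r!}\big\langle (g^\sharp)^{*r},\Phi\big\rangle,
\end{equation}
where $(g^\sharp)^{*r}$ is the $r$-fold convolution. The inner product is at most $\Lambda^r$ in magnitude, and $(2\pi\Lambda)^r/r! \leq e^{-r}$ for $r \geq 50\Lambda$. So the terms with $r>r_0$ contribute $O(1/Z)$.

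Now let $r\leq r_0$. Split $\Phi=\sum_{d\in\D}\Phi_d$, where $|\Phi_d|\leq1$ and $\Phi_d$ is supported on those petal sets in (a) that belong to $d$. On $\T^r$ define
$$ \tilde\Phi(\mathbf t) \coloneqq \Phi_d(s(\mathbf t))\,\varrho(t_1)\cdots\varrho(t_r). $$
By Parseval's identity on $\T^r$ and H\"older's inequality,
\begin{equation}\label{holder}
|\langle (g^\sharp)^{*r},\Phi_d\rangle| = |\langle g_I^{\otimes r},\tilde\Phi\rangle| \leq \Big(\sum_{k\in I}|m(k)|^{4/3}\Big)^{3r/4}\,\|\tilde\Phi*\tilde\Phi\|_2^{1/2}.
\end{equation}
The quantity $\|\tilde\Phi*\tilde\Phi\|_2^2$ is at most the measure of the set of quadruples with $\mathbf t^1+\mathbf t^2=\mathbf t^3+\mathbf t^4$ at which $\tilde\Phi$ is non-zero. Any three of the four points can serve as coordinates for this measure.

For such a quadruple, each $\mathbf t^a$ lies in $E^r$, and $d\,s(\mathbf t^a)$ is within $2\delta$ of a reduced fraction $b_a/v_a$, with $v_a$ as in (a). Since $8\delta<Y^{-4}$, the number
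$$ \frac{b_1}{v_1}+\frac{b_2}{v_2}-\frac{b_3}{v_3}-\frac{b_4}{v_4} $$
is an integer. So the least prime factor $p$ of $v_1$ divides $v_a$ for some $a\in\{2,3,4\}$. This prime is determined by $\mathbf t^1$ and is not in $\E$. Once $\mathbf t^1$ is given, $\mathbf t^a$ is therefore confined to a set of measure at most $\eta|E|^r$. We conclude that
$$ \|\tilde\Phi*\tilde\Phi\|_2^2 \leq 3\eta|E|^{3r}. $$
By Lemma \ref{crude} and \eqref{E-size}, we have $|E|\sum_{k\in I}|m(k)|^{4/3} \leq Z$. So \eqref{holder} is $O(\eta^{1/4}Z^r) = O(Z^{-r_0})$. Summing over $d \in \D$, we find that the terms $r\leq r_0$ of \eqref{series} contribute $O(1/Z)$ as well.
\end{proof}

\section{Proof of main theorem}\label{main-sec}

We shall show, assuming \eqref{standing}, that
\begin{equation}\label{goal}
\|G\|_1 \gg \ell^{2-\eps}\lambda^{-O(1)}.
\end{equation}
As $\eps$ is arbitrary, Theorem \ref{main} then follows from Propositions \ref{model} and \ref{upper}.

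\subsection*{Choice of blocks}
For each integer $i$ with $n^{1/2}\leq Z^i\leq n$, put $N_i \coloneqq Z^i$. Let $k_i$ be the largest integer for which $[k_i,\infty)$ has mass at least $N_i$. By Lemma \ref{crude} this mass is at most $2N_i$. So the intervals $[2^sk_i,2^{s+1}k_i)$ with $s\geq0$ are $N_i$-blocks. We call those of non-zero mass the \emph{blocks of level $i$}; there are $O(\ell^9)$ of them. Define
$$ \Lambda_i(h) \coloneqq \max_I \int_{|g_I|>N_i/\Gamma_h}|g_I|, $$
where $I$ ranges over the blocks of level $i$. This is non-decreasing in $h$, and is $O(\ell^4)$.

We claim that $\Lambda_i(0)\geq1/2$. Some block $I$ of level $i$ has mass $w\gg N_i/\ell^9$. Then $\|g_I\|_2^2\geq w$, while the set where $|g_I|\leq N_i/\Gamma_0$ contributes only $O(\ell^4N_i/\Gamma_0) = o(w)$ to $\|g_I\|_2^2$. Since $|g_I|\leq w$, the claim follows.

Consequently, for each $i$ there is $h<h_0$ with $\Lambda_i(h+1)\leq\ell^\eps\Lambda_i(h)$. By the pigeonhole principle we can fix $h<h_0$, a number $\Lambda\geq1/2$, and a set $\I$ of levels with
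\begin{equation}\label{I-size}
\frac{\ell}{\lambda\log Z} \ll \#\I \leq \ell,
\end{equation}
such that for all $i\in\I$
\begin{equation}\label{stable}
\tfrac12\ell^{-\eps}\Lambda \leq \Lambda_i(h) \leq \Lambda_i(h+1) \leq \Lambda.
\end{equation}
From now on $i$ ranges over $\I$. Let $I_i=[y_i,2y_i)$ be a block attaining $\Lambda_i(h)$, and let $E_i$ be the set where $|g_{I_i}|>N_i/\Gamma_h$. Let $\D_i$ be the set of integers $d$ supplied by Proposition \ref{cover} for $E_i$. Put
$$ D_i \coloneqq \max\D_i, \qquad B_i \coloneqq \bigcup_{d\in\D_i}B(d;\delta), \qquad \D \coloneqq \bigcup_{i}\D_i. $$
Then
\begin{equation}\label{D-size}
D_i\leq2\delta^{12}y_i \quad\text{and}\quad \#\D\leq\Gamma_h^{O(1)}=Z^{o(1)}.
\end{equation}

\subsection*{A test function for $g$}
The next lemma supplies the first logarithm, together with the factor $\Lambda$.

\begin{lemma}\label{test}
There are functions $F_i$, with frequencies in $[y_i,\infty)$, such that
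\begin{itemize}
\item[(i)] $|F_i|\leq1$ and $\sum_i|F_i|\leq 3$ everywhere;
\item[(ii)] $|F_i|\leq1/Z$ outside $B_i$;
\item[(iii)] $\|F_i\|_1\ll\Gamma_h^2/N_i$;
\item[(iv)] $\operatorname{Re}\langle g,F_i\rangle\gg\ell^{-\eps}\Lambda/\log Z$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\sigma_i$ equal $g_{I_i}/|g_{I_i}|$ on $E_i$ and zero elsewhere. Put
$$ u_i \coloneqq \frac{\Delta_{I_i}\sigma_i}{C\log Z} $$
for a large absolute constant $C$. By \eqref{stable},
\begin{equation}\label{u-corr}
\langle g,u_i\rangle = \frac{\Lambda_i(h)}{C\log Z} \gg \frac{\ell^{-\eps}\Lambda}{\log Z}.
\end{equation}
By \eqref{E-size} we have $\|u_i\|_2^2\leq|E_i|\leq Z^{o(1)}/N_i$ and $\|u_i\|_1\ll\ell^9|E_i|\ll\Gamma_h^2/N_i$. Riesz's theorem with exponent $\log Z$ gives, if $C$ is large enough,
$$ \int(|u_i|-1)_+^2 \leq \int|u_i|^{\log Z} \leq |E_i|/Z. $$
Split $\sigma_i$ into pieces supported on the sets $B(d;2\delta^4)$, $d\in\D_i$, and apply Lemma \ref{commute} to each piece. As $|1-e(dt)|\gg\delta$ outside $B_i$, we obtain
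$$ \|u_i1_{\T\setminus B_i}\|_2 \ll \#\D_i\cdot\delta\,|E_i|^{1/2}. $$
Since $N_l = Z^{l-i}N_i$, these estimates show that the non-negative function
$$ \xi_i \coloneqq (|u_i|-1)_+ + Z|u_i|1_{\T\setminus B_i} + \sum_{l\in\I:\ l>i}|u_l| $$
obeys $\|\xi_i\|_2\leq Z^{-1/2+o(1)}N_i^{-1/2}$.

Following \cite{mps}, let $\zeta_i$ be the function with non-negative frequencies, real mean, and real part $\xi_i$. Then $\|\zeta_i\|_2\leq\sqrt2\|\xi_i\|_2$. The function $\exp(-\zeta_i)$ has non-negative frequencies and modulus $\exp(-\xi_i)$, and $|1-\exp(-\zeta_i)|\leq|\zeta_i|$. Set
$$ F_i \coloneqq u_i\exp(-\zeta_i). $$
Its frequencies lie in $[y_i,\infty)$, and (ii) and (iii) are immediate. With $z_i \coloneqq \min(|u_i|,1)$ we have $|F_i|\leq z_i\exp(-\sum_{l>i}z_l)$. Comparing the sum of these quantities with $e\int_0^\infty e^{-x}\,dx$ gives (i). Finally, $u_i-F_i$ has frequencies in $[k_i,\infty)$, a set of mass at most $2N_i$. So
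$$ |\langle g,u_i-F_i\rangle| \leq 2N_i\|u_i-F_i\|_1 \leq 2N_i\|u_i\|_2\|\zeta_i\|_2 \leq Z^{-1/2+o(1)}, $$
and (iv) follows from \eqref{u-corr}.
\end{proof}

\subsection*{Choice of denominators}
Let $\Pi$ consist of the primes up to $Z$, together with all primes that divide an element of $\D$. Each element of $\D$ is at most $\exp(\ell^9)$, so $\#\Pi\leq2Z$. By \eqref{sieve},
\begin{equation}\label{sieved}
\|G_\Pi\|_1\ll\|G\|_1\log Z.
\end{equation}
Apply Proposition \ref{farey}, with $h+1$ in place of $h$, to every block of every level $i\in\I$. By \eqref{stable} we may use the same $\Lambda$ each time. Let $\E$ be the union of the resulting sets of primes. Then $\#(\Pi\cup\E)\leq\exp(O(\Lambda\log^2Z))$.

Call a prime \emph{medium-sized} if it is at most $Y^{1/(2\lambda)}$ and lies outside $\Pi\cup\E$. Give each squarefree product $q$ of medium-sized primes, including the empty product, the weight $1/q$. By Mertens' theorem, the total weight is
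$$ \gg \frac{\log Y}{\lambda\Lambda\log^2Z}. $$
The weighted mean number of prime factors is the sum of $\frac1{p+1}$ over medium-sized $p$, which is at most $\lambda$. So at least half of the weight is carried by those $q$ with at most $2\lambda$ prime factors. Hence there is $0\leq\nu\leq2\lambda$ such that the set $\Q$ of those $q$ with exactly $\nu$ prime factors obeys
\begin{equation}\label{Q-size}
\sum_{q\in\Q}\frac1q \gg \frac{\ell}{\Lambda\lambda^{O(1)}}.
\end{equation}
All elements of $\Q$ are at most $Y$. We shall often use the bound $\sum_{c\leq Y}1/c\leq\ell$.

\subsection*{The petals}
For small $\rho>0$, let $\psi_\rho \colon \T\to[0,1]$ equal $1$ when $\|x\|\leq\rho$, equal $0$ when $\|x\|\geq2\rho$, and be linear in between. For $i\in\I$, a medium-sized prime $p$, and $q\in\Q$, define
\begin{align*}
\varphi_i(x) &\coloneqq \max_{d\in\D_i}\psi_\delta(dx),\\
\kappa_{i,p}(x) &\coloneqq \max\{\psi_{2Y\delta}(rdx): d\in\D,\ d\leq D_i,\ 1\leq r\leq Y,\ p\nmid r\},\\
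\chi_{q,i}(t) &\coloneqq \varphi_i(qt)\prod_{p|q}\big(1-\kappa_{i,p}((q/p)t)\big).
\end{align*}
The first factor of $\chi_{q,i}$ restricts $qt$ to the Bohr sets of level $i$, and the other factors remove the kernels. The condition $d\leq D_i$ ensures that $\chi_{q,i}$ varies slowly compared with $F_i$. Indeed, by \eqref{D-size} its Lipschitz constant is
\begin{equation}\label{lip}
O(\lambda YD_i/\delta) = O(\delta^{10}y_i).
\end{equation}
A medium-sized prime $p$ divides no element of $\D$, and $16Y^3\delta<1/p$. So Lemma \ref{kernel} gives
\begin{equation}\label{kappa}
0\leq R_p\kappa_{i,p}\leq\#\D/p\leq Z^{-1+o(1)}.
\end{equation}

Let $X_q$ be the set of $t$ such that $\chi_{q,i}(t)\neq0$ for some $i$. We claim that the sets $X_q$, $q\in\Q$, are disjoint. Suppose that $\chi_{q,i}(t)$ and $\chi_{q',i'}(t)$ are both non-zero, with $q\neq q'$. By symmetry we may assume that $D_{i'}\leq D_i$. As $q$ and $q'$ are squarefree with the same number of prime factors, some prime $p$ divides $q$ but not $q'$. There is $d\in\D_{i'}$ with $\|q'dt\|\leq2\delta$, and so $\|q'd(q/p)t\|\leq2Y\delta$. But then $\kappa_{i,p}((q/p)t)=1$, a contradiction.

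Our test function for $G_\Pi$ is
$$ \Psi \coloneqq \sum_{q\in\Q}\sum_{i\in\I}\Psi_{q,i}, \qquad \Psi_{q,i}(t) \coloneqq F_i(qt)\chi_{q,i}(t). $$
By disjointness and Lemma \ref{test}(i), we have $|\Psi|\leq3$. Thus by \eqref{sieved} and \eqref{tail},
\begin{equation}\label{pair}
\|G\|_1\log Z \gg \operatorname{Re}\sum_j\sum_{q\in\Q}\sum_{i\in\I}\frac1j\langle g(j\,\cdot),\Psi_{q,i}\rangle - o(1),
\end{equation}
where $j$ ranges over the positive integers up to $n^4$ with no prime factor in $\Pi$. This range includes every divisor of every $q\in\Q$. We divide into three cases.

\subsection*{The terms with $j=q$}
As $t$ runs over the solutions of $qt=x$, the points $(q/p)t$ for $p|q$ run independently over the solutions of $pt'=x$, by the Chinese remainder theorem. Hence
$$ R_q\Psi_{q,i} = F_i\,\varphi_i\prod_{p|q}(1-R_p\kappa_{i,p}) = F_i+O(Z^{-1+o(1)}). $$
Here we used \eqref{kappa}, Lemma \ref{test}(i),(ii), and the fact that $\varphi_i=1$ on $B_i$. Since $\|g\|_1\ll\ell^3$, Lemma \ref{test}(iv) gives
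$$ \operatorname{Re}\langle g(q\,\cdot),\Psi_{q,i}\rangle \gg \ell^{-\eps}\Lambda/\log Z. $$
By \eqref{I-size} and \eqref{Q-size}, the contribution of these terms to \eqref{pair} is
\begin{equation}\label{main-term}
\gg \frac{\ell}{\Lambda\lambda^{O(1)}}\cdot\frac{\ell}{\lambda\log Z}\cdot\frac{\ell^{-\eps}\Lambda}{\log Z} \gg \ell^{2-\eps}\lambda^{-O(1)}.
\end{equation}
Note that $\Lambda$ has cancelled. It remains to show that all other terms contribute $o(1)$.

\subsection*{The terms with $j\nmid q$}
Let $c$ be the greatest common divisor of $j$ and $q$, and write $j=cj'$ and $q=cv$. Then $j'>1$ has no prime factor in $\Pi$. So $j'>Z$, and $j'$ is coprime to every $d\in\D$, as well as to $v$. If $t\in X_{cv}$, then $ct\in B(vd;2\delta)$ for some $d\in\D$.

Fix $c$ and $j'$, and let $V_d$ be the set in Lemma \ref{kernel} for the data $d,j',Y,2\delta$. Because the sets $X_{cv}$ are disjoint,
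\begin{align*}
\sum_v\sum_i|\langle g(cj'\,\cdot),\Psi_{cv,i}\rangle| &\leq 3\sum_{d\in\D}\int_\T|g(cj't)|\,1_{V_d}(ct)\,dt\\
&= 3\sum_{d\in\D}\int_\T|g|\,R_{j'}1_{V_d} \leq Z^{o(1)}\Big(\frac1{j'}+Y^2\delta\Big).
\end{align*}
Multiply by $1/(cj')$ and sum over $c\leq Y$ and $Z<j'\leq n^4$. The total is at most $Z^{o(1)}(1/Z+Y^2\delta)=o(1)$.

\subsection*{The terms in which $j$ is a proper divisor of $q$}
Write $j=c$ and $q=cv$, with $v>1$. Split $g=g_{(-\infty,k_i)}+g_{[k_i,\infty)}$.

We begin with the first piece. By \eqref{lip} and Jackson's theorem, $\chi_{q,i}$ is uniformly within $O(\delta^{10})$ of a trigonometric polynomial of degree less than $y_i/2$. The product of this polynomial with $F_i(q\,\cdot)$ has all its frequencies above $qy_i/2$. The frequencies of $g_{(-\infty,k_i)}(c\,\cdot)$ are all below $ck_i\leq qy_i/2$. So these two functions are orthogonal, and Lemma \ref{crude} gives
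$$ \langle g_{(-\infty,k_i)}(c\,\cdot),\Psi_{q,i}\rangle = O(\ell^4\delta^{10}). $$
There are at most $Y^2\ell$ triples $(c,q,i)$, so the total is $o(1)$.

The second piece contributes
\begin{equation}\label{high}
\sum_{i\in\I}\sum_{c\leq Y}\frac1c\sum_I\langle g_I,\Phi_{c,i}\rangle, \qquad \Phi_{c,i} \coloneqq \sum_{v>1:\ cv\in\Q}R_c\Psi_{cv,i},
\end{equation}
where $I$ ranges over the blocks of level $i$. We check the hypotheses of Proposition \ref{farey} for $\Phi_{c,i}$. The bound $|\Phi_{c,i}|\leq1$ follows from the disjointness of the $X_q$.

For (a), suppose that $x=ct$ and $\chi_{cv,i}(t)\neq0$. Then there is $d\in\D_i$ such that $dx$ is within $2\delta/v$ of a fraction $b/v$. If a prime $p$ divided both $b$ and $v$, we would have $\|d(v/p)x\|\leq2\delta$. This gives $\kappa_{i,p}((cv/p)t)=1$, which is impossible. Thus $x\in M(d,v)$. The prime factors of $v$ are medium-sized, and so lie outside $\E$.

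For (b), we bound the $k$-th Fourier coefficient of $R_c\Psi_{q,i}$, where $q=cv$. It equals
$$ \hat\Psi_{q,i}(ck) = \int_\T F_i(x)\varphi_i(x)\cdot\frac1q\sum_{t:\ qt=x}e(-ckt)\prod_{p|q}\big(1-\kappa_{i,p}((q/p)t)\big)\,dx. $$
Parametrise the solutions of $qt=x$ as $t=t_0+\sum_{p|q}b_p/p$, with $b_p$ running modulo $p$. The point $(q/p)t$ depends only on $b_p$. So, up to a phase, the average over $t$ is the product over $p|q$ of the averages
$$ \frac1p\sum_{b_p \bmod p} e(-ckb_p/p)\big(1-\kappa_{i,p}((q/p)t)\big). $$
Each of these has magnitude at most $1$. If $p|v$ and $p\nmid k$, then $p\nmid ck$. In that case the constant $1$ contributes nothing, and the magnitude is at most $\#\D/p$ by \eqref{kappa}. Therefore
$$ |\hat\Psi_{q,i}(ck)| \leq \|F_i\|_1(\#\D)^{2\lambda}\,\frac{\gcd(k,v)}{v}. $$
If $0<|k|\leq\exp(\ell^{10})$, then $k$ has $O(\ell^{10})$ prime factors. So $\gcd(k,v)$ takes at most $\ell^{O(\lambda)}$ values, and for each value the sum of $\gcd(k,v)/v$ over $v\leq Y$ is at most $\ell$. Using Lemma \ref{test}(iii) and \eqref{D-size}, we see that (b) holds with
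$$ \beta = \Gamma_h^{O(\lambda)}/N_i. $$

We applied Proposition \ref{farey} with the threshold $\tau=N_i/\Gamma_{h+1}$. As $\Gamma_{h+1}=\Gamma_h^{\lambda^2}$, we have $\beta\tau\leq1/\Gamma_0$, and so
$$ |\langle g_I,\Phi_{c,i}\rangle| \ll \ell^4/\Gamma_0. $$
Hence \eqref{high} is $O(\ell^{15}/\Gamma_0)=o(1)$.

Inserting \eqref{main-term} and these error bounds into \eqref{pair}, we obtain \eqref{goal}. This completes the proof of Theorem \ref{main}.

\begin{thebibliography}{99}

\bibitem{atkinson}
F. V. Atkinson, \emph{On a problem of Erd\H{o}s and Szekeres}, Canad. Math. Bull. \textbf{4} (1961), 7--12.

\bibitem{bedert}
B. Bedert, \emph{Large sum-free subsets of sets of integers via $L^1$-estimates for trigonometric series}, arXiv:2502.08624.

\bibitem{bk}
A. S. Belov, S. V. Konyagin, \emph{An estimate of the free term of a non-negative trigonometric polynomial with integer coefficients}, Izv. Math. \textbf{60} (1996), 1123--1182.

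\bibitem{bill}
C. Billsborough et al., \emph{On lower bounds for Erd\H{o}s--Szekeres products}, Proc. Amer. Math. Soc. \textbf{149} (2021), 4233--4246.

\bibitem{bg}
T. F. Bloom, B. Green, \emph{Remarks on the inverse Littlewood conjecture}, arXiv:2602.16482.

\bibitem{borwein}
P. Borwein, Computational Excursions in Analysis and Number Theory, Springer, 2002.

\bibitem{bourgain}
J. Bourgain, \emph{Estimates related to sumfree subsets of sets of integers}, Israel J. Math. \textbf{97} (1997), 71--92.

\bibitem{bc}
J. Bourgain, M.-C. Chang, \emph{On a paper of Erd\H{o}s and Szekeres}, J. Anal. Math. \textbf{136} (2018), 253--271.

\bibitem{es}
P. Erd\H{o}s, G. Szekeres, \emph{On the product $\prod_{k=1}^n(1-z^{a_k})$}, Acad. Serbe Sci. Publ. Inst. Math. \textbf{13} (1959), 29--34.

\bibitem{ft}
A. Frank, \'E. Tardos, \emph{An application of simultaneous Diophantine approximation in combinatorial optimization}, Combinatorica \textbf{7} (1987), 49--65.

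\bibitem{gs}
B. Green, T. Sanders, \emph{A quantitative version of the idempotent theorem in harmonic analysis}, Ann. of Math. \textbf{168} (2008), 1025--1054.

\bibitem{ik}
H. Iwaniec, E. Kowalski, Analytic Number Theory, American Mathematical Society, 2004.

\bibitem{kol}
M. N. Kolountzakis, \emph{On nonnegative cosine polynomials with nonnegative integral coefficients}, Proc. Amer. Math. Soc. \textbf{120} (1994), 157--163.

\bibitem{kon}
S. V. Konyagin, \emph{On a problem of Littlewood}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{45} (1981), 243--265.

\bibitem{mps}
O. C. McGehee, L. Pigno, B. Smith, \emph{Hardy's inequality and the $L^1$ norm of exponential sums}, Ann. of Math. \textbf{113} (1981), 613--618.

\bibitem{odlyzko}
A. M. Odlyzko, \emph{Minima of cosine sums and maxima of polynomials on the unit circle}, J. London Math. Soc. \textbf{26} (1982), 412--420.

\bibitem{sanders}
T. Sanders, \emph{On the Bogolyubov--Ruzsa lemma}, Anal. PDE \textbf{5} (2012), 627--655.

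\bibitem{shkredov}
I. D. Shkredov, \emph{On sets of large trigonometric sums}, Izv. Math. \textbf{72} (2008), 149--168.

\bibitem{tang}
Q. Tang, \emph{An improved lower bound for Erd\H{o}s--Szekeres products}, arXiv:2509.14182.

\bibitem{tao}
T. Tao, \emph{Some remarks on the lonely runner conjecture}, Contrib. Discrete Math. \textbf{13} (2018), no. 2, 1--31.

\bibitem{tv}
T. Tao, V. Vu, Additive Combinatorics, Cambridge University Press, 2006.

\bibitem{zyg}
A. Zygmund, Trigonometric Series, third edition, Cambridge University Press, 2002.

\end{thebibliography}
\end{document}
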